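# Four shear modes of Lie transport noise prevent blow-up in the 3D Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the three-dimensional Navier–Stokes equations with ordinary viscosity and Lie transport noise, which both transports and stretches vorticity. We show that four fixed shear modes of amplitude $A$ give global solutions with probability tending to one as $A\to\infty$. This holds on the torus and on $\mathbb R^3$, for arbitrary data in the critical space $H^{1/2}$, and with an external force. For slightly smoother data the blow-up probability decays polynomially in $A$. If the amplitude may be reset at finitely many stopping times, the solution is global almost surely. Previous results for Lie noise required hyperdissipation. The proof builds on the mechanism of Iyer and Novikov, in which averaging randomly translated copies of a field produces dissipation.

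## 1. Introduction

### 1.1 The problem and previous results

Holm's circulation-preserving noise [H] leads to the vorticity equation
$$
d\omega+\mathcal L_u\omega\,dt+A\sum_j\mathcal L_{\sigma_j}\omega\circ dW^j=\Delta\omega\,dt,
\qquad \mathcal L_u\omega=u\cdot\nabla\omega-\omega\cdot\nabla u. \tag{1}
$$
Can the noise be chosen so that all data in a given large ball have global solutions with probability close to one? The question goes back to Flandoli and Luo [FL, §1.2]. The best previous results are the following.

- Flandoli and Luo [FL] proved this after deleting the stretching term $\omega\cdot\nabla\sigma_j$ and projecting the remaining noise term. They explain why their method fails for (1).
- Agresti treated the energy-preserving noise $\sigma_j\cdot\nabla u$ in the velocity equation, first with hyperviscosity [A1] and then with the Laplacian [A2]. The data lie in subcritical spaces, such as $H^s$ with $s>1/2$.
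- Agresti, Butori and Luongo [ABL] treated Lie noise for subcritical data, provided that $\Delta$ is replaced by an operator whose symbol grows faster than $|\xi|^2$. They point out that the energy conservation used in [A2] is unavailable for (1).

All these results are on the torus. They use isotropic noise on many high frequencies, chosen according to the size of the data and the desired probability. We answer the question for (1) itself.

### 1.2 Results

Let $\mathcal O=(\mathbb R/2\pi n\mathbb Z)^3$ with $n\in\mathbb N$, or let $\mathcal O=\mathbb R^3$, in which case we put $n=1$. Let $\Pi$ be the orthogonal projection onto divergence-free fields, with mean zero on the torus. We write $H^s$ for the Sobolev space of such fields, with norm
$$\|u\|_s^2=\int\langle\xi\rangle^{2s}|\hat u|^2\,d\xi,\qquad \langle\xi\rangle=(1+|\xi|^2)^{1/2}.$$
On the torus, frequency integrals are sums.

The noise consists of independent Brownian motions $W^1,\dots,W^4$ and the fields
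$$
\sigma_1=e_1\cos x_3,\quad \sigma_2=e_1\sin x_3,\quad \sigma_3=e_2\cos x_3,\quad \sigma_4=e_2\sin x_3 .
$$
For $\theta\in\{0,1\}$ put $G_\sigma u=\Pi\big(\sigma\cdot\nabla u+\theta\sum_i u_i\nabla\sigma^i\big)$ and $G_j=G_{\sigma_j}$. We study
$$
du+\Pi(u\cdot\nabla u)\,dt+A\sum_{j=1}^4G_ju\circ dW^j=(\Delta u+f)\,dt,\qquad u(0)=u_0. \tag{2}
$$
For $\theta=1$ and $f=0$, the curl of (2) is (1). For $\theta=0$ the noise is of the type considered in [A2]. We assume throughout that
$$u_0\in H^{1/2},\qquad f\in L^1(0,\infty;H^{1/2})\cap L^2_{\rm loc}([0,\infty);H^{-1/2}).$$
Equation (2) then has a unique maximal strong solution, with lifetime $\tau$. If the data are smooth, the solution stays smooth in space up to $\tau$ (Lemma 3).

Fix $\delta\in(0,\frac12)$ and define
$$[u]_A^2=\int\langle\xi\rangle\min\{1,\langle\xi\rangle/A\}^{\delta}\,|\hat u(\xi)|^2\,d\xi .$$

**Theorem 1.** Let $\theta\in\{0,1\}$. There are $C,c>0$, depending only on $\delta$ and $\mathcal O$, such that for every $A\ge2n$,
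$$
\mathbb P(\tau<\infty)\le \varepsilon_A:=C\Big([u_0]_A+\int_0^\infty[f(t)]_A\,dt\Big)^2. \tag{3}
$$
Moreover:

**(a)** For all $u_0$ and $f$ as above, $\mathbb P(\tau=\infty)\to1$ as $A\to\infty$.

**(b)** For $\frac12<s<\frac34$,
$$\mathbb P(\tau<\infty)\le C_{s,\mathcal O}\,A^{1-2s}\big(\|u_0\|_s+\|f\|_{L^1H^s}\big)^2 .$$

**(c)** On the torus with $f=0$, let $\bar u$ be the average of $u$ over $(x_1,x_2)$. With probability at least $1-\varepsilon_A$, the solution is global and $\sup_{t\ge0}e^{cAt}\|u-\bar u\|_{1/2}<\infty$.

**Theorem 2.** Let $\theta\in\{0,1\}$. There is a feedback rule, independent of $u_0$, which resets the amplitude $A$ at stopping times, such that for every $u_0\in H^{1/2}$ the solution is global almost surely. The probability of at least $i$ resets is at most $2^{-i}$.

Part (b) with $\theta=1$ answers the question of §1.1 for every ball in $H^s$, $s>1/2$. Even for $\theta=0$, the theorem goes beyond [A2] in using four fixed modes, in covering $\mathbb R^3$ and large critical data, and in giving an explicit rate. Rescaling gives the same conclusions for any viscosity, and for shears of any fixed frequency $n$ on the standard torus.

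Including a force is significant. Recent preprints [O], [LR, Corollary 1.3] construct a smooth compactly supported force on $\mathbb R^3$ for which the deterministic solution from rest blows up. For that same force, Theorem 1 bounds the blow-up probability by $O(A^{-\delta})$. Our proofs do not use these preprints.

The anisotropy of our noise is essential to the proof, and we make no claim about isotropic Lie noise. The result of [A2] also includes subcritical Besov data that are not covered here.

### 1.3 The mechanism

Iyer and Novikov [IN] transport $N$ copies of a Burgers velocity field with independent Brownian translations, and repeatedly reset all copies to their average. No individual step is smoothing. Nevertheless, in the limit of frequent resetting the Fourier energies are damped at a rate proportional to $(1-1/N)|k|^2$, and this prevents shocks with high probability. The factor $1-1/N$ is the mean of $1-\delta_{ij}$, where $\delta_{ij}$ is the correlation of the $i$th and $j$th translations.

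Our noise realizes this mechanism inside the Navier–Stokes equations. It translates each plane $\{x_3=z\}$ rigidly by a Brownian motion. These planes are the copies, and vertical viscosity does the averaging. For the linear part of (2), the correlation $R(z,z')$ of the $k$th horizontal Fourier mode of $\omega_3$ solves
$$
\partial_tR=(\partial_z^2+\partial_{z'}^2-2|k|^2)R-A^2|k|^2\big(1-\cos(z-z')\big)R .
$$
Thus $1-\cos(z-z')$ replaces $1-\delta_{ij}$. Because the planes move rigidly, the noise does not stretch $\omega_3$. Stretching acts in one direction only, from $\omega_3$ to the horizontal vorticity.

Sections 3 and 4 turn these two facts into a Lyapunov functional. Section 5 shows that it controls the nonlinearity uniformly in $A$.

We also use several classical ideas: the closure of second moments for white-in-time flows [Kr, Ka], the triangular structure behind Zeldovich's antidynamo theorem [Z], anisotropic product estimates as in [CDGG], and Fourier weights that generate extra dissipation as in [BGM].

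**Notation.** Constants in $\lesssim$ and $\approx$ depend only on $\delta$ and $\mathcal O$, except in Section 2, where they may also depend on $A$ and $s$. The letter $M$ denotes a continuous local martingale.

## 2. Local theory

With $\omega=\operatorname{curl}u$, equation (2) is understood in the Itô form
$$
du=\big(\mathcal Au+\Pi(u\times\omega)+f\big)dt-A\sum_jG_ju\,dW^j,\qquad \mathcal A=\Delta+\frac{A^2}2\sum_jG_j^2 .
$$
The operator $\sigma_j\cdot\nabla$ is skew on $L^2$, and its commutator with $\langle\nabla\rangle^s$ has order $s$. Hence
$$|\langle G_ju,v\rangle_s+\langle u,G_jv\rangle_s|\lesssim\|u\|_s\|v\|_s.$$
Taking $v=G_ju$ gives
$$
2\langle\mathcal Au,u\rangle_s+A^2\sum_j\|G_ju\|_s^2\le-\|u\|_{s+1}^2+C_{A,s}\|u\|_s^2. \tag{4}
$$
For $s=\frac12$ and for $s\ge2$, Sobolev embedding gives
$$
\|\Pi(u\cdot\nabla v)\|_{s-1}\lesssim\|u\|_{s+1/2}\|v\|_{s+1/2}. \tag{5}
$$

Estimates (4) and (5) verify the hypotheses of Agresti and Veraar [AV, Theorem 3.3] for the triple $H^{s+1}\subset H^s\subset H^{s-1}$, with their parameters $\beta=3/4$ and $\rho=1$. That theorem gives the following.

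> For $\mathcal F_0$-measurable $u_0\in H^s$ and progressively measurable $f\in L^2_{\rm loc}H^{s-1}$, there is a unique maximal solution $u\in C([0,\tau_s);H^s)\cap L^2_{\rm loc}([0,\tau_s);H^{s+1})$. Almost surely on $\{\tau_s<\infty\}$,
> $$\sup_{t<\tau_s}\|u\|_s^2+\int_0^{\tau_s}\|u\|_{s+1}^2\,dt=\infty. \tag{6}$$

We set $\tau=\tau_{1/2}$.

**Lemma 3.** Almost surely on $\{\tau<\infty\}$, we have $\sup_{t<\tau}\|u\|_0<\infty$. If $u_0\in H^s$ and $f\in L^2_{\rm loc}H^{s-1}$ for an integer $s\ge2$, then $\tau_s=\tau$ almost surely.

*Proof.* Suppose that $X,Y,b\ge0$ and $dX+Y\,dt\le b(1+X)\,dt+dM$ on a stochastic interval. Then
$$e^{-\int_0^tb}(1+X_t)+\int_0^te^{-\int_0^{t'}b}\,Y_{t'}\,dt'$$
is a nonnegative local supermartingale. So $\sup X+\int Y<\infty$ almost surely on the event $\{\int b<\infty\}$.

For $X=\|u\|_0^2$ the nonlinear term cancels, and by (4) we can take $b=C+2\|f\|_0$. This proves the first claim.

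For the second claim, maximality gives $\tau_s\le\tau$. The Leibniz rule and the Gagliardo–Nirenberg inequalities give the standard bound
$$|\langle u\cdot\nabla u,u\rangle_s|\lesssim\|\nabla u\|_{L^3}\|u\|_{W^{s,6}}\|u\|_s\lesssim\|u\|_{3/2}\|u\|_{s+1}\|u\|_s .$$
We can therefore take $X=\|u\|_s^2$, $Y=\frac12\|u\|_{s+1}^2$ and $b=C(1+\|u\|_{3/2}^2+\|f\|_{s-1}^2)$. On $\{\tau_s<\tau\}$ we have $\int_0^{\tau_s}b<\infty$, so this event is null by (6). ∎

## 3. An exact identity for Fourier energies

Write $\xi=(k,\eta)$, where $k$ is the horizontal frequency, and put
$$\ell=(A|k|/2)^{1/2}.$$
The operators $G_j$ preserve $k$. On the torus, a field in $H^s$ with $k=0$ is horizontal and depends only on $x_3$, so every $G_j$ annihilates it.

For $k\ne0$, define
$$
e_\parallel=\frac{(k,0)}{|k|},\qquad e_T=\frac{(-k_2,k_1,0)}{|k|},\qquad e_P=\frac{|k|e_3-\eta e_\parallel}{|\xi|}.
$$
The vectors $e_T,e_P$ form an orthonormal basis of $\xi^\perp$. Write
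$$\hat u=Te_T+Pe_P,\qquad Q=|\xi|P .$$

For a horizontal unit vector $e$, let $G_{e,\pm}$ be the operator $G_\sigma$ with $\sigma=e\exp(\pm ix_3)$. With $\xi'=(k,\eta')=\xi\mp e_3$,
$$
\widehat{G_{e,\pm}u}(\xi)=i\,\Pi(\xi)\big[(e\cdot\xi)\,\hat u(\xi')\pm\theta\,(e\cdot\hat u(\xi'))\,e_3\big].
$$
We have
$$e_P(\xi)\cdot e_P(\xi')=\frac{\xi\cdot\xi'}{|\xi||\xi'|},\qquad \xi\cdot\xi'\mp\eta'=|\xi'|^2.$$
The components of $G_{e,\pm}u$ at $\xi$ are therefore as follows.

| | $e=e_\parallel$ | $e=e_T$ |
|---|---|---|
| $\theta=1$, components $(T,Q)$ | $i\lvert k\rvert\,\big(T(\xi'),\,Q(\xi')\big)$ | $\big(0,\,\pm i\lvert k\rvert T(\xi')\big)$ |
| $\theta=0$, components $(T,P)$ | $i\lvert k\rvert\,\big(T(\xi'),\,\frac{\xi\cdot\xi'}{\lvert\xi\rvert\lvert\xi'\rvert}P(\xi')\big)$ | $(0,0)$ |

Let $a_T,a_P$ be positive weights that depend only on $|k|$ and $|\eta|$ and are bounded by a multiple of $\langle\xi\rangle$. Let $\mathbf a$ be the Fourier multiplier with symbol $a=a_T\,e_T\otimes e_T+a_P\,e_P\otimes e_P$. On the torus we take $a$ to be scalar at $k=0$. Define
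$$
V(u)=\langle\mathbf au,u\rangle,\qquad \mathscr LV(u)=2\langle\mathbf au,\mathcal Au\rangle+A^2\sum_jV(G_ju).
$$
Thus $\mathscr LV$ is the Itô drift of $V$ under the linear equation. All terms converge absolutely for $u\in H^{3/2}$.

Expanding sines and cosines in exponentials gives
$$
\sum_jG_j^2=\frac12\sum_{e,\pm}G_{e,\pm}G_{e,\mp},\qquad \sum_jV(G_ju)=\frac12\sum_{e,\pm}V(G_{e,\pm}u).
$$
For each fixed $k$, the vector $e$ may run over any orthonormal horizontal basis. We use $\{e_\parallel,e_T\}$.

For a function of $\eta$, put $\partial_\pm g(\eta)=g(\eta\pm1)-g(\eta)$ and
$$
\mathcal Hg=|\xi|^2g-\ell^4\sum_\pm c_\pm\,\partial_\pm g .
$$
We write $\mathcal H_1$ for this operator when $c_\pm=1$, and $\mathcal H_0$ when
$$
c_\pm=\frac{(\xi\cdot(\xi\pm e_3))^2}{|\xi|^2|\xi\pm e_3|^2}=1-\frac{|k|^2}{|\xi|^2|\xi\pm e_3|^2}.
$$

Insert the table into $\mathscr LV$, shift $\eta$, and use $A^2|k|^2/2=2\ell^4$. The products $G_{e_T,\pm}G_{e_T,\mp}$ vanish. For $\theta=1$, with $q=a_P/|\xi|^2$, the modes $k\neq0$ contribute
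$$
-2\int\Big[\big(\mathcal H_1a_T-\ell^4q(\eta+1)-\ell^4q(\eta-1)\big)|T|^2+(\mathcal H_1q)|Q|^2\Big]d\xi \tag{7}
$$
to $\mathscr LV(u)$. For $\theta=0$ they contribute
$$
-2\int\Big[(\mathcal H_1a_T)|T|^2+(\mathcal H_0a_P)|P|^2\Big]d\xi. \tag{8}
$$
On the torus, the modes $k=0$ contribute $-2\sum a|\xi|^2|\hat u|^2$.

## 4. The Lyapunov functional

Put $\beta=2\delta$ and $\gamma=(1+\beta)/2$, so that $0<\beta<\gamma<1$. Define
$$
\rho=\big(|\xi|^2+A\langle k\rangle\big)^{1/2},\qquad m=\frac{\rho^{2+\beta}}{(A+\rho)^{1+\beta}},\qquad \Gamma=1+\Big(\frac{\ell}{\langle\xi\rangle}\Big)^\gamma .
$$
If $\langle\xi\rangle\le A$, then $\rho^2\le2A\langle\xi\rangle$. If $\langle\xi\rangle\geq A$, then $m\le\rho\lesssim\langle\xi\rangle$. Hence
$$
m\lesssim\langle\xi\rangle\min\{1,\langle\xi\rangle/A\}^\delta. \tag{9}
$$
Since $A\ge2$, the inequality $\rho>A$ forces $|\xi|>1$ and $\langle\xi\rangle\gtrsim\rho$. So
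$$
m\approx\rho\approx|\xi|\quad\text{and}\quad\Gamma\approx1\qquad\text{where }\rho>A. \tag{10}
$$

Define the dissipation
$$D(u)=\int m\,|\xi|^2\,\Gamma\,|\hat u|^2\,d\xi .$$
On $\mathbb R^3$ put $\mathcal D=D$. On the torus put $u_{\ne}=u-\bar u$ and $\mathcal D(u)=D(u)+AV(u_{\ne})$.

**Proposition 4.** The weights can be chosen so that:

1. $0<a_T,a_P\lesssim m$ everywhere, and $a_T,a_P\approx m$ where $\rho>A$. On the torus, $a=m$ at $k=0$.
2. $\mathscr LV\le-c_1\mathcal D$, where $c_1>0$ is independent of $A$.

The proof uses a one-dimensional supersolution. Fix $k\ne0$ and put
$$
L=\max(1,\ell),\qquad \mu=\ell^4/L^2\le L^2,\qquad r=(L^2+|\xi|^2)^{1/2}\le\rho,\qquad c_*=\max(c_+,c_-).
$$
For both operators and for $\eta\ge0$,
$$
0\le c_-\le c_+\le1,\qquad c_+\ge\frac{|\xi|^2}{2\langle\xi\rangle^2},\qquad c_+-c_-\lesssim\frac{c_+}{\langle\eta\rangle}. \tag{11}
$$
For $\mathcal H_0$, the second inequality follows from $\xi\cdot(\xi+e_3)\ge|\xi|^2$. The third is trivial for $\eta\le2$, and for $\eta\ge2$ it follows from $c_-\ge1-|\xi|^{-2}$.

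**Lemma 5.** Let $\mathcal H\in\{\mathcal H_0,\mathcal H_1\}$ and $w\in\{m,\,m/r^2\}$. There is an even function $g$ of $\eta$ such that $g\approx w$, uniformly in $A$ and $k$, and
$$
\mathcal Hg\ge w\Big(|\xi|^2+c_*\mu\big[1+(L/\langle\xi\rangle)^\gamma\big]\Big). \tag{12}
$$

*Proof.* By symmetry we may take $\eta\ge0$, so that $c_*=c_+$. We use the identity
$$
\sum_\pm c_\pm\partial_\pm g=c_-(\partial_++\partial_-)g+(c_+-c_-)\partial_+g. \tag{13}
$$

*Step 1: large frequencies.* Direct differentiation shows that both choices of $w$ satisfy
$$|w'|\lesssim |\eta|\,w/r^2,\qquad |w''|\lesssim w/r^2 .$$
Also $r^2w$ is nondecreasing in $|\eta|$. The first bound gives $w(\eta')\approx w(\eta)$ when $|\eta-\eta'|\lesssim L$. Consequently
$$|(\partial_++\partial_-)w|\lesssim w/L^2,\qquad |\partial_+w|\lesssim\langle\eta\rangle w/L^2 .$$
By (11) and (13),
$$
\mathcal Hw\ge(|\xi|^2-C_1c_*\mu)\,w. \tag{14}
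$$
Fix $R\ge2$ with $R^2\ge2C_1+3$. Where $\langle\xi\rangle\ge RL$ we have $|\xi|^2\ge(2C_1+2)\mu$, so $2w$ satisfies (12) in that region.

*Step 2: a bump function.* Put
$$y=\langle\eta\rangle/L,\qquad \varphi=y^{2-\gamma},\qquad h=(1+\epsilon\varphi)^{-2},$$
with $\epsilon\in(0,1)$ to be chosen. We have
$$\varphi''=(2-\gamma)L^{\gamma-2}\langle\eta\rangle^{-2-\gamma}\big(1+(1-\gamma)\eta^2\big)\gtrsim L^{-2}y^{-\gamma}.$$
Since $\varphi'(\eta)\ge0$, Taylor's formula shows that both $(\partial_++\partial_-)\varphi$ and $\partial_+\varphi$ are $\gtrsim L^{-2}y^{-\gamma}$. By (13) and the mean value theorem,
$$\sum_\pm c_\pm\partial_\pm\varphi\gtrsim c_*L^{-2}y^{-\gamma},\qquad |\partial_\pm\varphi|^2\lesssim L^{-2}y^{-\gamma}\varphi .$$
Since $\varphi(\eta\pm1)\approx\varphi(\eta)$, Taylor's formula also gives
$$
\partial_\pm h\le-\frac{2\epsilon\,\partial_\pm\varphi}{(1+\epsilon\varphi)^3}+\frac{C\epsilon^2|\partial_\pm\varphi|^2}{(1+\epsilon\varphi)^4}.
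$$
Hence there are $c_2,C_2>0$, independent of $\epsilon$, with
$$
\mathcal Hh\ge h\Big[|\xi|^2+c_*\mu\,\frac{\epsilon y^{-\gamma}}{1+\epsilon\varphi}\Big(c_2-C_2\frac{\epsilon\varphi}{1+\epsilon\varphi}\Big)\Big].
$$
Fix $\epsilon$ so small that $C_2\epsilon R^2\le c_2/2$ and $C_2\epsilon\le1$. For $y>R$, the square bracket is at least $|\xi|^2-L^2\ge0$. For $y\le R$ we have $h\approx1$, and
$$
\mathcal Hh\gtrsim|\xi|^2+c_*\mu y^{-\gamma}\gtrsim|\xi|^2+c_*\mu\big[1+(L/\langle\xi\rangle)^\gamma\big]. \tag{15}
$$
In particular $\mathcal Hh\ge0$ everywhere.

*Step 3: conclusion.* Set $g=2w+B\,w(0)\,h$. Where $\langle\xi\rangle\ge RL$, inequality (12) follows from Step 1 and $\mathcal Hh\ge0$. Elsewhere $y<R$ and $w\approx w(0)$, so (12) follows from (14) and (15) if the constant $B$ is large.

Finally,
$$\frac{w(0)}{w(\eta)}\le \frac{r(\eta)^2}{r(0)^2}\le1+y^2,\qquad h\lesssim(1+y^2)^{-1}.$$
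Therefore $g\approx w$. ∎

*Proof of Proposition 4.* Write $g_i[w]$ for the function of Lemma 5 associated with $\mathcal H_i$. It is an explicit function of $|k|$ and $|\eta|$. We first note that
$$
|\xi|^2\Gamma\le2(|\xi|^2+c_*\mu). \tag{16}
$$
Indeed, if $\ell\le\langle\xi\rangle$ then $\Gamma\le2$. Otherwise $\mu=\ell^2$, and (11) gives
$$|\xi|^2(\ell/\langle\xi\rangle)^\gamma\le|\xi|^2\ell^2/\langle\xi\rangle^2\le2c_*\mu.$$

*The case $\theta=0$.* Take $a_T=2g_1[m]$ and $a_P=2g_0[m]$. Then (8), (12) and (16) give $\mathscr LV\le-2D$.

*The case $\theta=1$.* Let $q_1=g_1[m/r^2]$. We construct $q\gtrsim m/r^2$ such that
$$
\mathcal H_1q\ge m\Gamma,\qquad |\xi|^2q\lesssim m,\qquad \ell^4q(\eta\pm1)\lesssim m\,(|\xi|^2+\mu). \tag{17}
$$
The function $q_1$ satisfies the last two bounds.

If $\ell\ge1$, take $q=2q_1$. By (12),
$$\mathcal H_1q\ge2m\,\frac{|\xi|^2+\ell^2\Gamma}{|\xi|^2+\ell^2}\ge m\Gamma .$$
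The last step is clear if $|\xi|\le\ell$, and otherwise follows from $1\le\Gamma\le2$.

If $\ell<1$, then $r=\langle\xi\rangle$ and $\Gamma\le2$. Put
$$q_0=\frac{m\,\mathbf 1_{\{|\eta|<1/2\}}}{|\xi|^2+2\ell^4}.$$
For $|\eta|<\frac12$ we have $\mathcal H_1q_0=m$ and $\mathcal H_1q_1\ge0$. For $|\eta|\ge\frac12$ we have $\mathcal H_1q_0\ge-Cm$ and $\mathcal H_1q_1\ge m/5$. So $q=2q_0+B'q_1$ satisfies $\mathcal H_1q\ge2m$ for a large constant $B'$. The other two bounds in (17) hold because
$$|\xi|^2q_0\le m,\qquad \ell^4q_0(\eta\pm1)\lesssim m\mathbf 1_{\{|\eta|>1/2\}}\lesssim m|\xi|^2.$$

Now take $a_P=|\xi|^2q$ and $a_T=B''g_1[m]$. If the constant $B''$ is large, then (12) and (17) show that the coefficient of $|T|^2$ in (7) is at least $2m(|\xi|^2+\mu)$. By (16) and (17), $\mathscr LV\le-2D$.

In both cases property 1 follows from the construction and (10). This completes the proof on $\mathbb R^3$.

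On the torus, $k\ne0$ implies $|k|\ge1/n$. Hence $\ell\ge1$, $\mu\gtrsim A$ and $c_*\gtrsim1$. By (12) and the choice of $B''$, each coefficient in (7) and (8) is then at least $cA$ times the corresponding coefficient in $V$. So we also have $\mathscr LV\le-cAV(u_{\ne})$. Averaging the two bounds gives property 2. ∎

## 5. The nonlinear estimate

**Proposition 6.** Let $u_1,u_2,u_3\in H^{3/2}$, and write $V_i=V(u_i)$ and $\mathcal D_i=\mathcal D(u_i)$. Uniformly in $A\ge2n$,
$$
|\langle\mathbf au_3,\,u_1\times\operatorname{curl}u_2\rangle|\lesssim\mathcal D_2^{1/2}\big(\mathcal D_1^{1/2}V_3^{1/2}+V_1^{1/2}\mathcal D_3^{1/2}\big). \tag{18}
$$

*Proof.* Put
$$X=|\hat u_1|,\qquad Y=|\xi||\hat u_2|,\qquad Z=m^{1/2}|a^{1/2}\hat u_3|.$$
Since $a\lesssim m$, the left side of (18) is bounded by a multiple of
$$\iint X(\xi_1)\,Y(\xi_2)\,Z(\xi_1+\xi_2)\,d\xi_1d\xi_2 .$$
The function $\rho$ is even, subadditive and at least $\sqrt A$.

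*Step 1: dyadic blocks.* For $\lambda=2^j\sqrt A$ with $j\ge0$, set
$$
S_\lambda=\{\lambda\le\rho<2\lambda\},\qquad \kappa_\lambda=\frac{\lambda}{A+\lambda},\qquad K_\lambda=\lambda\kappa_\lambda\ge\frac12,\qquad m_\lambda=K_\lambda\kappa_\lambda^\beta .
$$
On $S_\lambda$ we have $|k|\le\min(2\lambda,4\lambda^2/A)$ and $\lambda^2\le\langle\xi\rangle^2+A\langle\xi\rangle$. Therefore
$$
m\approx m_\lambda,\qquad |k|\lesssim K_\lambda\lesssim\langle\xi\rangle\qquad\text{on }S_\lambda. \tag{19}
$$
In particular, the horizontal projection of $S_\lambda$ has measure $\lesssim K_\lambda^2$.

Let $X_\lambda,Y_\lambda,Z_\lambda$ be the restrictions to $S_\lambda$. Let $d_{i,\lambda}^2$ and $v_{i,\lambda}^2$ be the contributions of $S_\lambda$ to $D(u_i)$ and $V(u_i)$. Then
$$
\|Y_\lambda\|_{L^2}\lesssim m_\lambda^{-1/2}d_{2,\lambda},\qquad \|Z_\lambda\|_{L^2}\lesssim m_\lambda^{1/2}v_{3,\lambda}. \tag{20}
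$$

*Step 2: low shear modes on the torus.* Let $u_1^\flat$ be the part of $u_1$ with frequencies in $S_{\sqrt A}\cap\{k=0\}$. The field $u_1^\flat\times\operatorname{curl}\bar u_2$ is vertical and depends only on $x_3$, so it is orthogonal to $\mathbf au_3$. Thus $u_1^\flat$ interacts only with $u_{2,\ne}$ and $u_{3,\ne}$.

There are $O(\sqrt A)$ frequencies in $u_1^\flat$, and on them $a=m\approx A^{-\delta}$. Hence
$$\|\hat u_1^\flat\|_{L^1}\lesssim A^{1/4+\delta/2}V_1^{1/2}\le A^{1/2}V_1^{1/2}.$$
In these interactions $\rho(\xi_1+\xi_2)\le3\rho(\xi_2)$, so $m(\xi_1+\xi_2)\lesssim m(\xi_2)$. By Young's inequality, their contribution is
$$\lesssim V_1^{1/2}D(u_2)^{1/2}\big(AV(u_{3,\ne})\big)^{1/2},$$
which is bounded by the right side of (18). From now on we remove these frequencies from $X$.

*Step 3: bounds on the velocity.* We claim that
$$
\|X_\lambda\|_{L^2_kL^1_\eta}\lesssim\Big(\frac{\kappa_\lambda^\gamma}{K_\lambda m_\lambda}\Big)^{1/2}d_{1,\lambda}\qquad(\lambda\ge2\sqrt A), \tag{21}
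$$
$$
\|X_\lambda\|_{L^1}\lesssim\kappa_\lambda^{(\gamma-\beta)/2}\,d_{1,\lambda}\qquad(\lambda\ge\sqrt A). \tag{22}
$$
Define
$$I_\lambda(k)=\int\mathbf 1_{S_\lambda}\,\frac{d\eta}{|\xi|^2\,\Gamma}.$$
By Cauchy–Schwarz, (21) follows from $\sup_kI_\lambda\lesssim\kappa_\lambda^\gamma/K_\lambda$. Likewise (22) follows from $\int I_\lambda\,dk\lesssim\kappa_\lambda^\gamma K_\lambda$, where $k=0$ is omitted when $\lambda=\sqrt A$.

Let $\lambda\ge2\sqrt A$. On $S_\lambda$, either $|k|\ge1$ or $|\xi|^2\ge\rho^2-\sqrt2A\ge\rho^2/2$. In both cases $|\xi|\ge1$ and $\rho\lesssim|\xi|+\ell$. So $\Gamma\gtrsim(\lambda/|\xi|)^\gamma$, and (19) gives
$$
I_\lambda(k)\lesssim\lambda^{-\gamma}\int(K_\lambda+|\eta|)^{\gamma-2}\,d\eta\lesssim\lambda^{-\gamma}K_\lambda^{\gamma-1}=\kappa_\lambda^\gamma/K_\lambda .
$$
Integrating over the horizontal projection of $S_\lambda$ gives the second bound.

Let $\lambda=\sqrt A$. Then $|k|\le4$ on $S_\lambda$, and for $k\ne0$,
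$$
I_\lambda(k)\le\ell^{-\gamma}\int\langle\xi\rangle^\gamma|\xi|^{-2}\,d\eta\lesssim A^{-\gamma/2}|k|^{-1-\gamma/2}.
$$
The integral or sum over $0<|k|\le4$ is $\lesssim A^{-\gamma/2}\approx\kappa_\lambda^\gamma K_\lambda$. This proves (21) and (22).

*Step 4: summation.* Let
$$J=\iint X_{\lambda_1}(\xi_1)\,Y_{\lambda_2}(\xi_2)\,Z_{\lambda_3}(\xi_1+\xi_2)\,d\xi_1d\xi_2 .$$
By subadditivity of $\rho$, if $J\ne0$ then the two largest $\lambda_i$ differ by a factor of at most two.

*Case I: $\lambda_1\le\min(\lambda_2,\lambda_3)$.* Then $\lambda_2\approx\lambda_3$. Young's inequality, (20) and (22) give
$$J\lesssim\kappa_{\lambda_1}^{(\gamma-\beta)/2}\,d_{1,\lambda_1}d_{2,\lambda_2}v_{3,\lambda_3}.$$
Since $\kappa_\lambda\le\lambda/A$ and $\gamma>\beta$, the sum over $\lambda_1\le A$ is geometric. Cauchy–Schwarz in $\lambda_2\approx\lambda_3$ bounds these terms by a multiple of $(\mathcal D_1\mathcal D_2V_3)^{1/2}$.

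For $\lambda>A$, (10) and Proposition 4 give $d_{i,\lambda}\approx\lambda v_{i,\lambda}$. So for $\lambda_1>A$,
$$J\lesssim\frac{\lambda_1}{\lambda_3}\,v_{1,\lambda_1}d_{2,\lambda_2}d_{3,\lambda_3}.$$
These terms sum to at most a multiple of $(V_1\mathcal D_2\mathcal D_3)^{1/2}$.

*Case II: $\lambda_1>\lambda:=\min(\lambda_2,\lambda_3)$.* Then $\lambda_1\ge2\sqrt A$ and $\lambda_1\approx\Lambda:=\max(\lambda_2,\lambda_3)$. Apply Young's inequality first in $\eta$ and then in $k$. We place $X_{\lambda_1}$ in $L^2_kL^1_\eta$, the factor at scale $\lambda$ in $L^1_kL^2_\eta$, and the remaining factor in $L^2$. On $S_\lambda$, the $L^1_kL^2_\eta$ norm is at most $CK_\lambda$ times the $L^2$ norm. By (20) and (21),
$$
J\lesssim\Big(\frac{\kappa_\Lambda^\gamma}{K_\Lambda m_\Lambda}\Big)^{1/2}K_\lambda\Big(\frac{m_\Lambda}{m_\lambda}\Big)^{1/2}d_{1,\lambda_1}d_{2,\lambda_2}v_{3,\lambda_3}.
$$
The prefactor equals
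$$
(\lambda/\Lambda)^{1/2}\kappa_\lambda^{(1-\beta)/2}\kappa_\Lambda^{(\gamma-1)/2}\le(\lambda/\Lambda)^{1/2}\kappa_\Lambda^{(\gamma-\beta)/2}\le(\lambda/\Lambda)^{1/2}.
$$
Sum the geometric series in $\lambda$, and apply Cauchy–Schwarz to the two comparable scales. The total is $\lesssim(\mathcal D_1\mathcal D_2V_3)^{1/2}$. ∎

## 6. Proofs of the theorems

### Proof of Theorem 1

Write $V_t=V(u(t))$ and $\mathcal D_t=\mathcal D(u(t))$. Put $\psi(t)=V(f(t))^{1/2}$ and $F=\int_0^\infty\psi\,dt$.

Apply Itô's formula for the squared norm to $\mathbf a^{1/2}u$ in the triple $H^1\subset H^0\subset H^{-1}$. Propositions 4 and 6 give, on $[0,\tau)$,
$$
dV_t\le\big(-c_1\mathcal D_t+C_3V_t^{1/2}\mathcal D_t+2\psi V_t^{1/2}\big)dt+dM_t .
$$
Here $C_3$ is four times the constant in (18). Put $c_0=(c_1/2C_3)^2$, which is independent of $A$, and define
$$\tau_*=\inf\{t<\tau:\ V_t\ge c_0\},\qquad\inf\emptyset=\infty .$$
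We have $2\psi V_t^{1/2}\le(\psi/F)(V_t+F^2)$, where $\psi/F$ is read as $0$ if $F=0$. Hence
$$
N_t=\exp\Big(-\int_0^t\frac\psi F\Big)(V_t+F^2)+\frac{c_1}{2e}\int_0^t\mathcal D_{t'}\,dt'
$$
is a nonnegative local supermartingale up to time $\tau_*\wedge\tau$.

On $\{\tau_*<\infty\}$ we have $\tau_*<\tau$ and $N_{\tau_*}\ge c_0/e$. Localization, the maximal inequality and (9) give
$$
\mathbb P(\tau_*<\infty)\le\frac e{c_0}(V_0+F^2)\le\varepsilon_A, \tag{23}
$$
which fixes the constant in (3). Fatou's lemma also gives $\int_0^{\tau_*\wedge\tau}\mathcal D_t\,dt<\infty$ almost surely.

Consider the event $\{\tau_*=\infty,\ \tau<\infty\}$. Almost surely on this event, $V_t$ is bounded, $\int_0^\tau\mathcal D_t\,dt$ is finite, and $\|u\|_0$ is bounded by Lemma 3. By (10) and Proposition 4,
$$
\|u\|_{1/2}^2\le C_A\big(V(u)+\|u\|_0^2\big),\qquad \|u\|_{3/2}^2\le C_A\big(D(u)+\|u\|_0^2\big).
$$
So the event is null by (6). That is,
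$$
\tau=\infty\quad\text{almost surely on }\{\tau_*=\infty\}. \tag{24}
$$
Together with (23), this proves (3).

Part (a) follows by dominated convergence. Part (b) follows by taking $\delta=2s-1$, since then $[u]_A^2\le A^{1-2s}\|u\|_s^2$.

For (c), put $V_{\ne}=V(u_{\ne})$ and $\mathcal D_{\ne}=\mathcal D(u_{\ne})\ge AV_{\ne}$. The linear part of the equation commutes with $u\mapsto u_{\ne}$, and $\bar u\times\operatorname{curl}\bar u$ is orthogonal to $\mathbf au_{\ne}$. Apply (18) to the triples $(u,u_{\ne},u_{\ne})$ and $(u_{\ne},\bar u,u_{\ne})$. Before $\tau_*\wedge\tau$ this gives
$$
\begin{aligned}
dV_{\ne}&\le\Big(-\frac{c_1}2\mathcal D_{\ne}+C(\mathcal D\,\mathcal D_{\ne}V_{\ne})^{1/2}\Big)dt+dM\\
&\le\Big(-\frac{c_1}4A+C'\mathcal D\Big)V_{\ne}\,dt+dM .
\end{aligned}
$$
Thus $\exp\big(c_1At/4-C'\int_0^t\mathcal D\big)V_{\ne}$ is a nonnegative local supermartingale, and so it is almost surely bounded. On $\{\tau_*=\infty\}$ we have $\int_0^\infty\mathcal D<\infty$. On the torus, $V^{1/2}$ is equivalent to $\|\cdot\|_{1/2}$ for fixed $A$. This proves (c) with $c=c_1/8$. ∎

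### Proof of Theorem 2

The preceding argument also applies when $u_0$ and $f$ are $\mathcal F_0$-measurable. One multiplies $N$ by indicators of $\mathcal F_0$-events on which $V_0+F^2$ is bounded. Then (23) holds conditionally on $\mathcal F_0$, and (24) is unchanged.

Set $t_0=0$. Suppose the solution has been constructed up to a stopping time $t_i$. On $\{t_i<\infty\}$, let $A_i$ be the least integer $A\ge2n$ such that
$$
C\Big([u(t_i)]_A+\int_0^\infty[f(t)]_A\,dt\Big)^2\le\frac12,
$$
where $C$ is the constant in (3). This integer exists by dominated convergence, and it is $\mathcal F_{t_i}$-measurable.

On each of the countably many events $\{t_i<\infty,\ A_i=A\}$, solve (2) from time $t_i$ with amplitude $A$ and the Brownian motions $W^j(t_i+\cdot)-W^j(t_i)$. Put $t_{i+1}=t_i+\tau_*$, where $\tau_*$ refers to this restarted problem. On $\{t_i=\infty\}$ put $t_{i+1}=\infty$.

If $t_{i+1}$ is finite, it precedes the blow-up time of the restarted solution. So $u(t_{i+1})\in H^{1/2}$ and the construction continues. If $t_i<\infty=t_{i+1}$, the restarted solution is almost surely global by (24).

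By the conditional form of (23),
$$\mathbb P(t_{i+1}<\infty)\le\tfrac12\,\mathbb P(t_i<\infty).$$
Hence $\mathbb P(t_i<\infty)\le2^{-i}$. Almost surely there are finitely many resets, and the concatenated solution is global. ∎
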